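# Decision Problems in Multilevel Polynomial Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sugishita and Carvalho proved that $k$-level linear programming is $\Sigma^p_{k-1}$-complete, so that each level costs one Boolean quantifier. Their proof uses rational solutions of polynomial size, which nonlinear programs lack. We show that, from the third level on, the same principle holds for arbitrary polynomial objectives and constraints. For every $k\ge3$, the threshold and unboundedness problems of $k$-level polynomial programming are complete for $\Sigma^p_{k-2}$ with an oracle for the bilevel problem. The key step is a substitute for small rational solutions: every nonempty set defined with boundedly many real quantifier blocks contains a point that is the only solution of an $\exists\forall$ formula of polynomial size. It follows that the real polynomial hierarchy satisfies $\Sigma_{k+1}\mathbb R=\mathrm{NP}^{\Sigma_k\mathbb R}$ for all $k\ge2$. In particular, it coincides with the ordinary polynomial hierarchy as soon as its second level lies there. Our hardness proof also settles a conjecture of Schaefer and Štefankovič on compact quantifier domains.

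## 1. Introduction

In a multilevel program, several players decide in turn, and each anticipates the optimal reactions of those who decide later. The model goes back to Bracken and McGill [4], and its applications are surveyed in [8]. Many of them are nonlinear. Revenue is a product of price and quantity, and costs, risks and regularization terms are often quadratic.

We consider optimistic programs with a fixed number $k$ of levels, in which all objectives and constraints are polynomials. We ask how much each level adds to the complexity of two questions: whether a given objective value can be reached, and whether the instance is unbounded.

For linear programming (LP) the answer is known. Jeroslow [10] proved that $k$-level LP is $\Sigma^p_{k-1}$-hard. Buchheim [5] gave the matching upper bound for $k=2$, and Sugishita and Carvalho [20] gave it for all $k$, including unboundedness. Their later papers treat coupling constraints [21] and bilevel integer programs [22]. The upper bound in [20] rests on the existence of rational solutions of polynomial size, which turns each continuous decision into a Boolean one. Sontag [19] had found the same phenomenon for sentences about the reals with addition and order. Nonlinear formulations are named in [20] as a direction for further work.

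Less is known about them. Bolte et al. [3] proved that polynomial bilevel programming is $\Sigma_2^p$-hard. Poss et al. [15] placed robust problems with decision-dependent uncertainty in the first three levels of the *real polynomial hierarchy*. The $k$-th level $\Sigma_k\mathbb R$ of this hierarchy consists of the languages reducible to sentences about the real field with $k$ quantifier blocks [6, 9, 18]. Every level lies in PSPACE [2, 17]. Recently, Meiburg [13] placed each level in the counting hierarchy, and the preprint [14] does so for the second level.

These upper bounds do not say how one level relates to the next. In the Boolean case, $\Sigma^p_{k+1}=\mathrm{NP}^{\Sigma^p_k}$ because a machine can guess the first block and write it on the query tape. Over the reals this argument fails. The constraints $x_1=2$ and $x_{i+1}^2=x_i$ already force algebraic numbers of exponential degree. Distinct solutions of a polynomial system can also agree in exponentially many digits. To our knowledge, no level of the real hierarchy was known to arise from the previous one through an oracle with binary queries, and no collapse was known to propagate upward.

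We prove that solutions nevertheless have short descriptions. For each fixed $k$, a solvable $k$-level instance has an optimal solution that is singled out by a *bilevel* instance of polynomial size. Guessing such descriptions shows that each level beyond the second adds exactly one Boolean quantifier. The same argument gives the oracle characterization and the upward collapse for the real hierarchy, from its second level on. We do not settle the step from the first level to the second.

Several ingredients have precedents. Łojasiewicz inequalities are used to manipulate real quantifiers in [18], and related compactness arguments for two blocks appear in [11]. Reduction to critical values is a basic method of real algebraic geometry [2], and we borrow the notion of a generating family from symplectic topology [23]. Halving arguments are classical in learning theory [12]. Meiburg [13] selects a real root by a short list of derivative signs, which he evaluates in the counting hierarchy. Our tests instead use the positions of the other roots and require no counting.

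**Paper Structure.** Section 2 defines the problems and states the theorems. Section 3 proves hardness, and Section 4 constructs the short descriptions and derives membership. Section 5 treats convex subclasses and the limits of the method, and Section 6 concludes.

**Conventions.** Formulas are first-order formulas over $\mathbb R$ in the language $\{0,1,+,-,\times,=,<\}$, and their size is their length. A $\Sigma_k$ formula is a prenex formula with $k$ alternating, possibly empty, quantifier blocks, the first of which is existential. A $\Pi_k$ formula starts with a universal block. A *circuit* uses the operations $+,-,\times$ and the constants $1$ and $1/2$. The letter $N$ denotes the size of the given formula or instance. Bounds written as $O(1)$ or $\mathrm{poly}(N)$ may depend on the fixed number of levels or blocks. Completeness refers to polynomial-time many-one reductions, and oracle machines are ordinary Turing machines.

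## 2. Main Results

A $k$-level instance has variables $x=(x_1,\dots,x_k)$, where player $l$ controls $x_l\in\mathbb R^{n_l}$. Player $l$ has a polynomial objective $f_l(x)$ and a vector $h_l(x)$ of constraint polynomials. Polynomials are given as sums of monomials, with rational coefficients in binary and exponents in unary. For $l=k,\dots,1$, define

$$
\mathcal F_l(x_1,\dots,x_{l-1})=\{(x_l,\dots,x_k): h_l(x)\ge0,\ (x_{l+1},\dots,x_k)\in\mathcal S_{l+1}(x_1,\dots,x_l)\},
$$

and let $\mathcal S_l(x_1,\dots,x_{l-1})$ be the set of minimizers of $f_l$ on this set. For $l=k$ the condition involving $\mathcal S_{l+1}$ is omitted. The feasible and optimal solutions of the instance are the elements of $\mathcal F_1$ and $\mathcal S_1$, and its value is $\inf_{\mathcal F_1}f_1$. For affine data this is the model of [20].

The two decision problems are as follows.

- **$k$-VAL.** Given an instance and a rational number $t$, does some feasible $x$ satisfy $f_1(x)\le t$?
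- **$k$-UNB.** Given an instance, is its value $-\infty$?

As in [20], we keep track of restrictions under which hardness persists.

- **(C1)** Only the last player has constraints.
- **(C2)** These constraints confine every variable to $[0,1]$.
- **(C3)** All objectives are affine, all constraints have degree at most two, and all coefficients are integers of absolute value at most $n_1+\dots+n_k$.

**Theorem 1.** *Let $k\ge3$.*

1. *The problem $k$-VAL is complete for $(\Sigma^p_{k-2})^{2\text{-VAL}}$, even under (C1)–(C3).*
2. *The problem $k$-UNB is complete for the same class, even under (C1) and (C3).*

Let $\Sigma_k\mathbb R$ be the class of languages reducible to the set of true $\Sigma_k$ sentences, and let $\Pi_k\mathbb R$ be the class of their complements. The class $\Sigma_1\mathbb R$ is usually written $\exists\mathbb R$. Without (C2), it is routine to show that $k$-VAL is $\Sigma_k\mathbb R$-complete. The substance of Theorem 1 is the following identity.

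**Theorem 2.** *For every $k\ge2$,*
$$\Sigma_{k+1}\mathbb R=\mathrm{NP}^{\Sigma_k\mathbb R}.$$
*Hence $\Sigma_k\mathbb R=(\Sigma^p_{k-2})^{\Sigma_2\mathbb R}$ for every $k\ge3$.*

**Corollary 3.**

1. *If $\Sigma_k\mathbb R=\Pi_k\mathbb R$ for some $k\ge2$, then $\Sigma_j\mathbb R=\Sigma_k\mathbb R$ for all $j\ge k$.*
2. *We have $\bigcup_k\Sigma_k\mathbb R=\mathrm{PH}$ if and only if $\Sigma_2\mathbb R\subseteq\mathrm{PH}$.*
3. *If $\Sigma_2\mathbb R=\Sigma_2^p$, then $\Sigma_k\mathbb R=\Sigma_k^p$ for all $k\ge2$.*

These results follow from an estimate on the size of solutions. A *name* of a point $a\in\mathbb R^n$ is a $\Sigma_2$ formula $\nu(x)$ whose only solution is $x=a$.

**Theorem 4.** *Fix $k$.*

1. *Every nonempty set defined by a $\Sigma_k$ formula of size $N$ contains a point with a name of size $\mathrm{poly}(N)$.*
2. *If a $k$-level instance has a feasible solution, then it has one with a name of polynomial size. The same holds for optimal solutions, and for the value when it is finite.*

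A name $\exists y\,\forall z\,\varphi(x,y,z)$ can be read as a bilevel instance. Write $\neg\varphi$ as $\exists z'\,[P=0]$ for a polynomial $P$. The leader chooses $(x,y)$ and requires $s=0$. The follower chooses $(z,z',s)$ to maximize $s$ subject to $s^2=s$ and $sP=0$. This instance is feasible, and all its feasible solutions have $x=a$.

## 3. Proof of Hardness

The goal of this section is the following statement.

**Lemma 5.** *For every $k\ge1$, the problem $k$-VAL is $\Sigma_k\mathbb R$-hard under (C1)–(C3), and $k$-UNB is $\Sigma_k\mathbb R$-hard under (C1) and (C3).*

We will turn an arbitrary formula into a zero-sum game with a polynomial payoff on compact cubes. The same transformation is the starting point of Section 4.

We use Renegar's bounds for quantifier elimination [17]. Consider a prenex formula with $\omega$ blocks of sizes $m_1,\dots,m_\omega$ and with $m_0\ge1$ free variables. Suppose it involves $s\ge2$ integer polynomials of degree at most $d\ge2$ and coefficient bit length at most $\tau$. Put $E=(sd)^{2^{O(\omega)}m_1\cdots m_\omega}$. Then there is an equivalent quantifier-free formula with at most $E^{m_0}$ integer polynomials, of degree at most $E$ and bit length at most $(\tau+m_0)E$.

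Call a formula *moderate* if it has $O(1)$ blocks and $\mathrm{poly}(N)$ variables, and if the number, degrees and bit lengths of its polynomials are at most $2^{\mathrm{poly}(N)}$. A set is moderate if such a formula defines it. By Renegar's bounds, every moderate set has a quantifier-free moderate definition. We use these formulas only for estimates and never write them down.

**Lemma 6.**

1. *A moderate set $Y\subseteq\mathbb R$ has at most $2^{\mathrm{poly}(N)}$ boundary points. The nonzero ones have absolute value between $2^{-2^{\mathrm{poly}(N)}}$ and $2^{2^{\mathrm{poly}(N)}}$. In particular, there is $M=\mathrm{poly}(N)$ such that $2^{-2^M}\in Y$ whenever $Y$ contains all sufficiently small positive numbers.*
2. *Let a moderate formula define sets $\Gamma_u\subseteq\mathbb R^2$ depending on real parameters $u$. There is a power of two $D$, with $2\le D\le2^{\mathrm{poly}(N)}$, that has the following property. Whenever $\Gamma_u$ has empty interior, there is $\gamma\in(0,1]$ such that*
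$$|m|\ge c^D\qquad\text{for all }(c,m)\in\Gamma_u\text{ with }m\ne0,\ |c|\le\gamma .$$

*Proof.* Take quantifier-free moderate definitions. In (1), every boundary point is a root of one of the nonzero polynomials, and Cauchy's root bounds apply.

For (2), substitute $u$, and let $P(c,m)$ be the product of those polynomials that do not become identically zero. Choose $D>\deg P$, independently of $u$. A point of $\Gamma_u$ with $P\ne0$ would be an interior point, so $P$ vanishes on $\Gamma_u$.

Divide $P$ by the largest power of $m$ that divides it. It still vanishes at the points of $\Gamma_u$ with $m\ne0$, and now $P(c,0)$ is a nonzero polynomial of degree less than $D$. Choose $C>0$ with $|P(c,0)-P(c,m)|\le C|m|$ on $[-1,1]^2$. Then choose $\gamma\in(0,1]$ with $|P(c,0)|\ge Cc^D$ for $|c|\le\gamma$. This proves the claim for $|m|\le1$, and it is trivial for $|m|>1$. ∎

The number $2^{-2^M}$ is obtained from $1/2$ by $M$ squarings. It therefore has a circuit and an existential definition of size polynomial in $M$.

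**Lemma 7.** *Fix $r\ge1$. From a $\Sigma_r$ formula $W(u)$ one can compute in polynomial time a circuit $\Phi(u,c,\xi_1,\dots,\xi_r)$ such that the function*
$$g(u,c)=\max_{\xi_1}\min_{\xi_2}\max_{\xi_3}\cdots\ \Phi(u,c,\xi_1,\dots,\xi_r),$$
*where each $\xi_j$ ranges over a unit cube, is nondecreasing in $c$ and satisfies*
$$\neg W(u)\iff g(u,c)\le0\ \text{ for some }c\in(0,1].$$
*When all inputs lie in $[0,1]$, every gate of $\Phi$ has absolute value at most $\mathrm{poly}(N)$.*

*Proof.* Write $W=W_1$, where $W_j=\exists x_j\,\neg W_{j+1}$ for $j<r$ and $W_r=\exists x_r\,\varphi$ with $\varphi$ quantifier-free. By the usual introduction of auxiliary variables for subterms and subformulas (see [18]), which are added to $x_r$, we may assume that $\varphi$ is a conjunction of equations of the forms $y=1$, $y+y'=y''$ and $yy'=y''$. Write these equations as $e_i=0$.

Let $\xi_j=(a_j,b_j,c_j)$ range over a unit cube, where $a_j$ has the dimension of $x_j$ and $b_j,c_j$ are scalars. If $b_j>0$, then $\xi_j$ represents the vector $x_j=(2a_j-\mathbf 1)/b_j$. Every real vector has such a representation. Put $\pi_j=b_jc_j$ and $c_0=c$, and define

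$$g_r=\sum_i\bigl((b_1\cdots b_r)^2e_i\bigr)^2,\qquad g_{j-1}=\max_{\xi_j}\bigl(c_{j-1}\pi_j^{D_j}-g_j\bigr)\quad(j=r,\dots,1).$$

The powers of two $D_r,\dots,D_1$ are chosen below, in this order. The factor $(b_1\cdots b_r)^2$ clears all denominators, so $g_r$ is a polynomial. Each $g_j$ is continuous and does not depend on $c_0,\dots,c_{j-1}$.

We prove by downward induction on $j$ that, whenever $b_1,\dots,b_{j-1}>0$,

$$W_j\iff \text{some }\xi_j\text{ has }\pi_j>0\text{ and }g_j\le0,\tag{1}$$

$$\neg W_j\iff g_{j-1}\le0\text{ for some }c_{j-1}\in(0,1].\tag{2}$$

For $j=r$, (1) holds by construction. Moreover, (2) for $j$ gives (1) for $j-1$. It remains to derive (2) from (1).

If $g_{j-1}\le0$ with $c_{j-1}>0$, then $g_j>0$ wherever $\pi_j>0$, so $W_j$ fails.

Conversely, suppose that $W_j$ fails. By (1) and compactness, the function
$$\mu(t)=\min\{g_j:\pi_j\ge t\},\qquad t\in(0,1],$$
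is positive and nondecreasing. Its graph has empty interior and has a moderate definition, with the earlier variables as parameters. Let $D_j$ be the exponent that Lemma 6(2) provides for this definition. Then $\mu(t)\ge t^{D_j}$ on some interval $(0,\gamma]$. Monotonicity gives $\mu(t)\ge\gamma^{D_j}t^{D_j}$ on all of $(0,1]$. Thus $g_j\ge\gamma^{D_j}\pi_j^{D_j}$ wherever $\pi_j>0$. These points are dense in the cube, so the inequality holds everywhere. Taking $c_{j-1}=\gamma^{D_j}$ proves (2).

Unfolding the recursion shows that $g=g_0$ has the stated form, with
$$\Phi=\sum_{j=1}^r(-1)^{j-1}c_{j-1}\pi_j^{D_j}+(-1)^rg_r .$$
Since $r$ is fixed, every $D_j$ can be taken to be $2^{p_j(N)}$ for a fixed polynomial $p_j$. The powers are computed by repeated squaring and stay in $[0,1]$. Each summand of $g_r$ has a circuit of constant size. This gives the bounds on the circuit and on its gates. ∎

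**Lemma 8.** *Fix $r\ge1$. From a $\Sigma_r$ sentence one can compute in polynomial time a set $K\subseteq[0,1]^n$ of vectors $x=(x_1,\dots,x_r)$ and an affine function $\ell$ with the following properties.*

1. *Within the cube, $K$ is defined by linear equations and by equations $y=z^2$ between coordinates. All coefficients, including those of $\ell$, are integers of polynomial magnitude.*
2. *With $x_1,\dots,x_{r-1}$ ranging over unit cubes, all optima in the alternating expression*
$$V=\min_{x_1}\max_{x_2}\cdots\operatorname*{opt}_{x_r:\,x\in K}\ell(x)\tag{3}$$
*are attained. We have $V<0$ if the sentence is true and $V>0$ if it is false.*

*Proof.* Apply Lemma 7 with no free variables. By Lemma 6(1), there is $\delta=2^{-2^{\mathrm{poly}(N)}}$ such that $g(\delta)\le0$ if the sentence is false. If it is true, then $g(\delta)>0$. Since $\{g(\delta)\}$ is moderate, we then have $g(\delta)>\delta'$ for a suitable $\delta'=2^{-2^{\mathrm{poly}(N)}}$. Hence the value $\min_{\xi_1}\max_{\xi_2}\cdots$ of the circuit $\delta'-\Phi(\delta,\xi)$ has the required sign. All its optima are attained, by continuity and compactness.

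Let the integer $B=\mathrm{poly}(N)$ bound all gate values. Represent the value of gate $i$ as $B(2y_i-1)$ with $y_i\in[0,1]$. Each gate gives an equation of degree at most two. Replace every product $yy'$ by $2z^2-(y^2+y'^2)/2$ with a new variable $z=(y+y')/2$, and introduce a new variable for every square. All new variables lie in $[0,1]$ and are determined uniquely by $\xi$. Add them to the last block, clear denominators, and put $\ell=2y_{\rm out}-1$. ∎

*Proof of Lemma 5.* Apply Lemma 8 with $r=k$. Give player $l$ the objective $(-1)^{l+1}\ell$, and give the last player the constraints $x\in K$, including all variable bounds.

If one of $x_1,\dots,x_{l-1}$ lies outside its cube, then $\mathcal S_l$ is empty. Otherwise, downward induction shows that $\mathcal S_l$ is nonempty and that $\ell$ equals the corresponding inner value of (3) on it. So the instance attains the value $V$, and $k$-VAL with $t=0$ decides the sentence. Padding with dummy variables ensures (C3).

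For $k$-UNB, give the first player a new variable $\lambda$. Give the last player a new variable $z$ and the constraints $\lambda\ge0$ and $z=\lambda\ell(x)$. Replace the first objective by $z$. The other players react as before, so the value is $-\infty$ if $V<0$ and $0$ if $V>0$. ∎

## 4. Proof of Membership

Section 4.1 approximates any number that has a short definition by elements of finite sets with short *existential* definitions. Section 4.2 shows that every element of such a set has a short name. Section 4.3 passes to the limit, and Section 4.4 derives the remaining theorems.

### 4.1. Value Functions and Critical Values

For a locally Lipschitz function $f$, let $\partial f(x)$ be Clarke's generalized gradient. We use the following facts [7, Chapter 2]. The set $\partial f(x)$ is nonempty, and $\partial(-f)=-\partial f$. It is the convex hull of all limits of $\nabla f(x^i)$, where $x^i\to x$ through points of differentiability. It is also the set of all $p$ such that, for every direction $d$,
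$$p^\top d\le\limsup_{x'\to x,\ t\downarrow0}\frac{f(x'+td)-f(x')}{t}.$$
Taking $x'=x-td$ in this description shows that

$$f(x')\le f(x)+p^\top(x'-x)+o(\|x'-x\|)\quad\Longrightarrow\quad p\in\partial f(x).\tag{4}$$

A smooth function $L(x,y)$ is a *generating family* for $f$ if, for every $x$ and every $p\in\partial f(x)$, there is $y$ with
$$L(x,y)=f(x),\qquad\nabla_yL(x,y)=0,\qquad\nabla_xL(x,y)=p .$$
A smooth function is a generating family for itself, with no variables $y$.

For $\omega\in\mathbb R^m$, put
$$\lambda_i(\omega)=\sin^2\omega_1\cdots\sin^2\omega_i\,\cos^2\omega_{i+1}\quad(0\le i<m),\qquad\lambda_m(\omega)=\sin^2\omega_1\cdots\sin^2\omega_m .$$
These functions sum to one, and they take every vector of convex weights as a value. Below, "periodic" means $2\pi$-periodic in each coordinate.

**Lemma 9.** *Let $f(x,z)$, with $x\in\mathbb R^m$, be locally Lipschitz and periodic in $z$. Let $L(x,z,y)$ be a generating family for $f$ that is periodic in $(z,y)$. Then*
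$$L'(x;z_0,y_0,\dots,z_m,y_m,\omega)=\sum_{i=0}^m\lambda_i(\omega)L(x,z_i,y_i)$$
*is a generating family for both $\max_zf(x,z)$ and $\min_zf(x,z)$.*

*Proof.* By changing signs, it suffices to treat $F(x)=\max_zf(x,z)$, which is locally Lipschitz. Say that $p$ is *realized at $x$* if some $(z,y)$ satisfies
$$L(x,z,y)=F(x),\qquad\nabla_{(z,y)}L(x,z,y)=0,\qquad\nabla_xL(x,z,y)=p .$$

Suppose that $F$ is differentiable at $x$, and let $z$ attain the maximum. For all $z'$,
$$f(x',z')\le F(x')=f(x,z)+\nabla F(x)^\top(x'-x)+o(\|x'-x\|).$$
By (4), $(\nabla F(x),0)\in\partial f(x,z)$. Hence $\nabla F(x)$ is realized at $x$.

By periodicity, the witnesses $(z,y)$ can be taken in a fixed compact set. Passing to a subsequence shows that, for arbitrary $x$, every limit of gradients $\nabla F(x^i)$ with $x^i\to x$ is realized at $x$.

Now let $p\in\partial F(x)$. By Carathéodory's theorem, $p=\sum_{i=0}^m\lambda_i(\omega)p_i$ for some $\omega$, where each $p_i$ is realized at $x$ by some $(z_i,y_i)$. At this point $L'=F(x)$ and $\nabla_xL'=p$, and all derivatives in $z_i$ and $y_i$ vanish. Finally, $\nabla_\omega L'=F(x)\,\nabla_\omega\sum_i\lambda_i=0$. ∎

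**Lemma 10.** *Let $\theta\in[0,1]$ be the only solution of a formula $\psi(t)$ of size $N$ with $O(1)$ blocks. There is an existential formula $\sigma(\varepsilon,v)$ of size $\mathrm{poly}(N)$ such that, for every $\varepsilon>0$, the set $S_\varepsilon=\{v:\sigma(\varepsilon,v)\}$ is finite and nonempty, and*
$$\operatorname{dist}(\theta,S_\varepsilon)\to0\qquad\text{as }\varepsilon\downarrow0.$$

*Proof.* Apply Lemma 7 to $W=\neg\psi$. By Lemma 6(1), there is $\delta=2^{-2^{\mathrm{poly}(N)}}$ with $g(\theta,\delta)\le0$. For $t\ne\theta$ we have $g(t,\delta)>0$, so continuity gives $g(\theta,\delta)=0$. Define

$$U(R)=\min_{t\in[0,1]}\max_{\xi_1}\min_{\xi_2}\cdots\bigl(t+R\,\Phi(t,\delta,\xi)\bigr).\tag{5}$$

For $R\ge0$, this equals $\min_t\,(t+R\,g(t,\delta))$, which is at most $\theta$. For each $\eta>0$, the function $g(\cdot,\delta)$ is bounded away from zero on $[0,\theta-\eta]$, and it is nonnegative everywhere. Therefore $U(R)\to\theta$ as $R\to\infty$.

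Replace each optimized coordinate in (5) by the squared cosine of a new variable. The payoff becomes smooth and periodic in these variables. Apply Lemma 9 once per block, from the inside out. This gives a generating family $L(R,y)$ for $U$, computed by a circuit from $R$ and the sines and cosines of the coordinates of $y$. In each application, $m$ is at most the number of variables in (5), so the circuit grows by a polynomial factor. There are $O(1)$ applications, and the final circuit has polynomial size.

Let $S_\varepsilon$ be the set of critical values of $L(1/\varepsilon,\cdot)$. It contains $U(1/\varepsilon)$, because $\partial U(1/\varepsilon)$ is nonempty. It is defined by
$$\exists R\,\exists y\ \bigl[R\varepsilon=1,\ \nabla_yL(R,y)=0,\ L(R,y)=v\bigr].$$
This becomes an existential formula of polynomial size once we replace each pair $(\cos y_i,\sin y_i)$ by a point of the unit circle and introduce a variable for every gate of circuits for $L$ and its partial derivatives. By Sard's theorem, $S_\varepsilon$ has measure zero. Being semialgebraic, it is finite. ∎

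### 4.2. Names for the Elements of a Finite Set

A finite set with a short definition can have exponentially many elements, and their leading digits need not distinguish them. We distinguish two elements by the way the set looks from each of them.

**Lemma 11.** *Let $S\subseteq\mathbb R$ be a finite set defined by an existential formula of size $N$. Every element of $S$ has a name of size $\mathrm{poly}(N)$.*

*Proof.* Apply Lemma 6(1) to $S$ and to its set of differences. We get $|S|\le2^{\mathrm{poly}(N)}$, and the distance between any two distinct elements lies in $[2^e,2^{e+1})$ for an integer $e$ with $|e|\le2^{\mathrm{poly}(N)}$. For such $e$, repeated squaring along the binary expansion of $|e|$ defines $2^e$ by a polynomial-size system of equations with a unique solution. We may therefore use these numbers as constants, placing their definitions in the outer existential block of the name.

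*Step 1: any two elements are separated by a short existential test.* Let $a<b$ belong to $S$, and choose $\rho=2^e$ with $\rho\le b-a<2\rho$. For integers $0\le j<3|S|$, consider the test
$$\tau_j(x):\qquad\exists y\in S\ \ \bigl[\,j\rho\le y-x<(j+1)\rho\,\bigr].$$
It has polynomial size. We claim that some $\tau_j$ holds at $a$ and fails at $b$.

Suppose not. Let $y\in S$ satisfy $0\le y-a<3|S|\rho$, and put $j=\lfloor(y-a)/\rho\rfloor$. Then $\tau_j(a)$ holds, so $\tau_j(b)$ holds too. This gives $y'\in S$ with $|(y'-b)-(y-a)|<\rho$, and hence
$$0<y'-y<3\rho .$$
Starting from $y=a$, we can repeat this step $|S|$ times. We obtain $|S|+1$ distinct elements of $S$, a contradiction.

*Step 2: halving.* Let $a_0$ be the element to be named, and put $T_0=S$. We construct sets $T_i$ and points $a_i\in T_i$.

If $|T_i|\ge2$, let $b_i$ be an element of $T_i\setminus\{a_i\}$ nearest to $a_i$. Step 1 gives a test that separates $a_i$ from $b_i$, and this test splits $T_i$ into two nonempty parts. Let $T_{i+1}$ be a part of size at most $|T_i|/2$. Let $a_{i+1}$ be whichever of $a_i$ and $b_i$ lies in it. After $m\le\log_2|S|$ steps, we reach $T_m=\{a_m\}$.

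The tests always refer to the original set $S$. Thus "$x\in T_i$" is the conjunction of "$x\in S$" with $i$ tests or negated tests, and it has polynomial size.

*Step 3: recovering $a_i$ from $a_{i+1}$.* If $a_{i+1}=a_i$, let $\kappa_i(x,x')$ be the formula $x=x'$.

Otherwise $a_{i+1}=b_i$. Choose $\rho=2^e$ with $\rho\le|a_i-b_i|<2\rho$, let $s$ be the sign of $a_i-b_i$, and let $\kappa_i(x,x')$ be the formula
$$\rho\le s\,(x-x')<2\rho .$$
Then $\kappa_i(a_i,b_i)$ holds. Any $x\in T_i$ with $\kappa_i(x,b_i)$ satisfies $|x-a_i|<\rho\le|b_i-a_i|$, so $x=a_i$ by the choice of $b_i$.

In both cases, $a_i$ is the only $x\in T_i$ that satisfies $\kappa_i(x,a_{i+1})$. Consider
$$\nu(x_0):\qquad\exists x_1\cdots\exists x_m\ \Bigl[\ \bigwedge_{i=0}^m x_i\in T_i\ \wedge\ \bigwedge_{i=0}^{m-1}\kappa_i(x_i,x_{i+1})\Bigr].$$
The bracket holds for $x_i=a_i$. Conversely, it forces $x_m=a_m$, then $x_{m-1}=a_{m-1}$, and finally $x_0=a_0$. It is a conjunction of polynomially many existential and universal formulas of polynomial size. After renaming bound variables, $\nu$ has a $\Sigma_2$ prenex form of polynomial size. ∎

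### 4.3. Names for Solutions

**Lemma 12.** *Let $\theta\in\mathbb R$ be the only solution of a formula of size $N$ with $O(1)$ blocks. Then $\theta$ has a name of size $\mathrm{poly}(N)$.*

*Proof.* The bijection $t\mapsto\frac12\bigl(1+\frac{t}{1+|t|}\bigr)$ from $\mathbb R$ to $(0,1)$ has a quantifier-free graph. We may therefore assume $\theta\in[0,1]$. Take $\sigma$ and $S_\varepsilon$ from Lemma 10.

The set $\{(v-\theta,\varepsilon):\varepsilon>0,\ v\in S_\varepsilon\}$ is moderate. It has empty interior, since every $S_\varepsilon$ is finite. Lemma 6(2) gives a power of two $D$, with $2\le D\le2^{\mathrm{poly}(N)}$, and a number $\gamma>0$ such that

$$(v-\theta)^D\le\varepsilon\qquad\text{whenever }\varepsilon>0,\ v\in S_\varepsilon,\ |v-\theta|\le\gamma.\tag{6}$$

The values of $\gamma$ for which (6) holds form a moderate set that contains all small positive numbers. By Lemma 6(1), we may take $\gamma=2^{-2^{\mathrm{poly}(N)}}$.

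Similarly, the set of $\varepsilon>0$ with $\operatorname{dist}(\theta,S_\varepsilon)<\gamma/2$ is moderate and contains all small positive numbers. It therefore contains some $\varepsilon_0=2^{-2^{\mathrm{poly}(N)}}$. The finite set $S_{\varepsilon_0}$ has an existential definition of polynomial size. By Lemma 11, some $v_0$ with $|v_0-\theta|<\gamma/2$ has a name $\nu_0$ of polynomial size.

Let $\nu(x)$ be the formula
$$\exists w\ \Bigl[\nu_0(w)\ \wedge\ \forall\varepsilon\,\forall v\,\Bigl(\bigl(\varepsilon>0\wedge\sigma(\varepsilon,v)\wedge|v-w|<\tfrac\gamma2\bigr)\to(v-x)^D\le\varepsilon\Bigr)\Bigr].$$
By (6), $\nu(\theta)$ holds.

Conversely, suppose that $\nu(x)$ holds, so that $w=v_0$. Choose $v_\varepsilon\in S_\varepsilon$ with $v_\varepsilon\to\theta$ as $\varepsilon\downarrow0$. For small $\varepsilon$ we have $|v_\varepsilon-v_0|<\gamma/2$, and hence $(v_\varepsilon-x)^D\le\varepsilon$. In the limit, $(\theta-x)^D\le0$. Since $D$ is even, $x=\theta$.

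The formula $\sigma$ occurs in the premise, so its quantifiers become universal. The values $\gamma$ and $(v-x)^D$ are expressed by repeated squaring, using further universal variables whose defining equations are added to the premise. Thus $\nu$ has a $\Sigma_2$ prenex form of polynomial size. ∎

*Proof of Theorem 4(1).* We first select a point by a standard definable choice. For a nonempty semialgebraic set $Y\subseteq\mathbb R$, let $Y'$ consist of $0$ and all numbers $a\pm1$ and $(a+b)/2$, where $a,b$ are boundary points of $Y$, possibly equal. The set $Y'$ is finite and meets $Y$. Put $\operatorname{ch}(Y)=\min(Y\cap Y')$. The statement $t=\operatorname{ch}(Y)$ is expressed by one fixed first-order formula with a predicate for $Y$.

Let $X\subseteq\mathbb R^n$ be the given set. Exactly one point $a$ satisfies the $n$ conditions
$$a_i=\operatorname{ch}\{x_i:\ x\in X,\ x_1=a_1,\dots,x_{i-1}=a_{i-1}\},\qquad i=1,\dots,n,$$
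and this point belongs to $X$. Each condition is a formula in $a_1,\dots,a_i$ with $O(1)$ blocks and polynomial size. The same is true of their conjunction, because blocks in different conjuncts can be merged.

Lemma 12 therefore applies to each coordinate of $a$. The conjunction of the $n$ resulting names, in prenex form, is a name of $a$. ∎

### 4.4. Main Analysis

**Lemma 13.** *Fix $k$. The feasible set and the optimal set of a $k$-level instance, and its value when finite, are defined by formulas of polynomial size with $O(1)$ blocks. The problems $k$-VAL and $k$-UNB belong to $\Sigma_k\mathbb R$.*

*Proof.* Let $O_{k+1}$ be a true quantifier-free formula. For $l=k,\dots,1$, write $x'=(x_1,\dots,x_{l-1},x_l',\dots,x_k')$ and put

$$
\begin{aligned}
F_l(x)&:\quad h_l(x)\ge0\ \wedge\ O_{l+1}(x),\\
O_l(x)&:\quad F_l(x)\ \wedge\ \forall x_l'\cdots\forall x_k'\,\bigl[F_l(x')\to f_l(x)\le f_l(x')\bigr].
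\end{aligned}\tag{7}
$$

These formulas express feasibility and optimality for player $l$. They have polynomial size, since $k$ is fixed. By induction, $O_l$ has a $\Pi_{k-l+1}$ prenex form, so $F_1$ has a $\Pi_{k-1}$ prenex form. Hence $\exists x\,[F_1(x)\wedge f_1(x)\le t]$ has a $\Sigma_k$ prenex form.

A finite value is the greatest lower bound of $f_1$ on $\mathcal F_1$, which can be defined with $O(1)$ further blocks. By Lemma 6(1), it exceeds $-2^{2^M}$ for some $M=\mathrm{poly}(N)$. The instance is therefore unbounded if and only if a feasible $x$ has $f_1(x)\le-2^{2^M}$. This threshold can be generated by repeated squaring in the first block. ∎

Lemma 13 and Theorem 4(1) together give Theorem 4(2).

*Proof of Theorem 2.* Consider a sentence $\exists x\,\psi(x)$, where $\psi$ is a $\Pi_k$ formula. A nondeterministic machine guesses a $\Sigma_2$ formula $\nu(x)$ within the size bound of Theorem 4(1). It then asks the oracle about the two sentences
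$$\exists x\,\nu(x)\qquad\text{and}\qquad\exists x\,[\nu(x)\wedge\neg\psi(x)].$$
Both have $\Sigma_k$ prenex forms, because $k\ge2$. The machine accepts if the first is true and the second is false.

If it accepts, then $\nu$ has a solution and all its solutions satisfy $\psi$. Conversely, if $\psi$ is satisfiable, Theorem 4(1) provides a name that leads to acceptance. Thus $\Sigma_{k+1}\mathbb R\subseteq\mathrm{NP}^{\Sigma_k\mathbb R}$.

For the reverse inclusion, take a nondeterministic polynomial-time machine with an oracle in $\Sigma_k\mathbb R$. Use the auxiliary variables from the proof of Lemma 7 and sum the squares of the equations. We may then assume that every query is a $\Sigma_k$ sentence with matrix $P=0$ for odd $k$, or $P\ne0$ for even $k$, where $\deg P\le4$. By padding, the number of queries, the block sizes and the bit length of the coefficients depend only on the input length.

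Treating the coefficient bits $q$ as free variables gives a single $\Sigma_k$ formula $Q(q)$ of polynomial size that expresses the answer to query $q$. By the Cook–Levin construction, acceptance is equivalent to the existence of bits that encode an accepting run with queries $q_i$ and answers $o_i$ satisfying

$$\bigwedge_i\Bigl[\bigl(o_i=1\wedge Q(q_i)\bigr)\vee\bigl(o_i=0\wedge\neg Q(q_i)\bigr)\Bigr].\tag{8}$$

Bits are real variables with $z^2=z$. The resulting sentence has a $\Sigma_{k+1}$ prenex form of polynomial size.

The second assertion of the theorem follows by induction on $k$. ∎

*Proof of Corollary 3.* Suppose $\Sigma_k\mathbb R=\Pi_k\mathbb R$. The first machine in the preceding proof can then replace its second query by one that must be answered positively. Only positive occurrences of $Q$ are needed in (8), so $\Sigma_{k+1}\mathbb R\subseteq\Sigma_k\mathbb R$. Theorem 2 carries this equality to all higher levels, which proves (1).

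Parts (2) and (3) follow by induction from Theorem 2 and $\Sigma^p_{j+1}=\mathrm{NP}^{\Sigma^p_j}$. For (2) we also use that $\Sigma_j^p\subseteq\Sigma_j\mathbb R$ and that $\Sigma_2\mathbb R$ has a complete problem. ∎

*Proof of Theorem 1.* By Lemmas 5 and 13, both problems are $\Sigma_k\mathbb R$-complete, with or without the stated restrictions, and $2$-VAL is $\Sigma_2\mathbb R$-complete. Apply Theorem 2. ∎

## 5. Extensions and Limitations

The formulas (7) keep their quantifier structure if we allow strict inequalities, binary variables, or followers who are optimal only up to a given additive tolerance. The upper bounds and Theorem 4 therefore cover these variants as well.

One might hope that convexity removes the need for an oracle. The next theorem shows that it only postpones that need by one or two levels.

**Theorem 14.**

1. *Suppose that every player has an affine objective and a linear matrix inequality in $x$ as its constraint. For $k\ge2$, the threshold problem is $\Sigma_{k-1}\mathbb R$-complete. Hardness needs only linear constraints and constraints of the form $t\ge z^2$.*
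2. *Suppose that all constraints are linear and every player minimizes the squared Euclidean distance from the full decision vector to a rational target point. For $k\ge3$, the threshold problem is $\Sigma_{k-2}\mathbb R$-hard.*

*Proof.* (1) Apply Lemma 8 with $r=k-1$. For each equation $y=z^2$ in the definition of $K$, the last player has a variable $t$ and the constraint $t\ge z^2$, which is a linear matrix inequality of order two. This player minimizes the sum of these variables. Player $r$ imposes the equations $t=y$, the linear equations of $K$, and the bounds of the cube. The feasible choices of player $r$ are then exactly those with $x\in K$. With objectives $(-1)^{l+1}\ell$ for $l\le r$, the instance attains the value (3).

For membership we use Ramana's extended dual [16]. It is a semidefinite program of polynomial size, written explicitly in terms of the primal data. Weak duality holds, and if the primal value is finite, then the dual attains that value. Also, positive semidefiniteness of a matrix $A$ has both an existential definition, $\exists C\,[A=CC^\top]$, and a universal one. Hence $O_k$ has a $\Sigma_1$ definition as well as a $\Pi_1$ definition. This settles $k=2$. For $k\ge3$, use the $\Sigma_1$ definition in the premise in (7) and the $\Pi_1$ definition elsewhere. Then $O_{k-1}$ is $\Pi_1$, which saves one block.

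(2) Apply Lemma 8 with $r=k-2$. In this proof, $x_i$ denotes a single coordinate. Give player $r$ a further coordinate $\tau$, and add to $K$ the equation $\|x\|^2=(n+1)\tau$, where $x\in[0,1]^n$ now includes $\tau$. For any values of the other coordinates in $[0,1]$, this equation has exactly one solution $\tau\in[0,1]$. So (3) is unchanged.

Within the cube, $K$ is now defined by inequalities
$$q_j(x)=\sum_i\alpha_{ji}x_i^2+\ell_j(x)\ge0,\qquad j=1,\dots,J,$$
with $\alpha_{ji}\in\{-1,0,1\}$ and $\ell_j$ affine. Put $\alpha_{0i}=0$ and $\ell_0=q_0=0$.

Player $r+1$ has variables $s_0,\dots,s_J\ge0$ with sum one. This player also has variables $y_{jih}$, for $1\le h\le2+\alpha_{ji}$, subject to
$$\max(0,s_j+x_i-1)\le y_{jih}\le\min(s_j,x_i).$$
We make $s$ binary by the device of Audet et al. [1]. The last player minimizes $\|z-\mathbf1\|^2$ subject to $z_j\le s_j$ and $z_j\le1-s_j$, and player $r+1$ imposes $z=0$.

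Thus, for $x$ in the cube, player $r+1$ selects one index $j$ with $s_j=1$, and $y_{j'ih}=s_{j'}x_i$ for all $j'$. Write $X=(x,s,y,z)$. The sum $\sum_{j'}s_{j'}\ell_{j'}(x)$ agrees with a linear function $\Lambda(s,y)$ at these points. Give player $r+1$ the objective $\|X\|^2+\Lambda(s,y)$. When index $j$ is selected, it equals
$$3\|x\|^2+1+q_j(x).$$
Hence index $0$ is optimal if and only if $x\in K$.

Player $r$ imposes $x\in[0,1]^n$ and $s_0=1$. This enforces exactly $x\in K$, and then $\|X\|^2=3(n+1)\tau+1$. Give each player $l\le r$ the objective
$$\|X\|^2-3(n+1)\tau-1+(-1)^{l+1}\ell(x).$$
The instance attains the value (3). Each objective is a squared distance from $X$ to a rational point, up to terms that are constant for the player concerned. For the first player, the constant is absorbed into the threshold. ∎

In particular, trilevel programming with linear constraints and strictly convex quadratic objectives is $\exists\mathbb R$-hard. By Corollary 3 and Theorem 14, the following four statements are equivalent.

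- Multilevel polynomial programming lies in PH for every fixed number of levels.
- Bilevel polynomial programming lies in PH.
- Trilevel semidefinite programming lies in PH.
- Four-level programming with linear constraints and squared-distance objectives lies in PH.

Lemma 8 also proves a conjecture from the revised version of [18]. It states that $\Sigma_k\mathbb R$ does not change when all quantifiers range over a closed bounded interval and the matrix is a positive combination of strict inequalities. The cases $k\le2$ are recorded there as known. For even $k$, the condition $V<0$ in (3) is the sentence
$$\exists x_1\,\forall x_2\cdots\forall x_k\ [\,x\notin K\ \vee\ \ell(x)<0\,]$$
over unit cubes, which has the required form. For odd $k$, it is equivalent to
$$\exists x_1\,\forall x_2\cdots\exists x_k\,\exists z\ [\,x\in K\ \wedge\ \ell(x)+z=0\,]$$
over unit cubes, because $|\ell|\le1$ and $V\neq0$. This sentence uses only equations. For odd $k$, Schaefer and Štefankovič [18] show that equations and strict inequalities give the same class on closed bounded domains. An affine substitution converts $[0,1]$ into their interval $[-1,1]$.

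Our method has two limits. First, it does not prove $\Sigma_2\mathbb R=\mathrm{NP}^{\exists\mathbb R}$. That equality would allow the class in Theorem 1 to be written as $(\Sigma^p_{k-1})^{1\text{-VAL}}$, in complete analogy with the linear case. The names in Lemma 11 contain negated tests, and we do not know how to avoid the resulting universal block. Second, the degrees of our polynomial bounds grow with $k$, so the results concern a fixed number of levels.

## 6. Conclusions

We have determined the complexity of the threshold and unboundedness problems for multilevel polynomial programming. Each level beyond the second adds one Boolean quantifier, as in the linear case, although solutions may be algebraic numbers of exponential degree. Polynomial-size bilevel descriptions take over the role that small rational solutions play for linear programs. The same descriptions show that the real polynomial hierarchy is the ordinary polynomial hierarchy relative to an oracle for its own second level.

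The main remaining question is whether an oracle for single-level problems suffices. A positive answer would follow if the names in Theorem 4 could be made existential.
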